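\documentclass[11pt,a4paper]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{lem}{Lemma}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[lem]{Note}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\D{\mathbb D}
\def\C{\mathcal C}\def\cL{\mathcal L}\def\1{\mathbf 1}\def\eps{\varepsilon}
\def\bg{\boldsymbol\gamma}\def\sw{\mathsf w}\def\sg{\mathsf g}
\def\lr{\leftrightarrow}\def\nlr{\nleftrightarrow}\def\bchi{\overline\chi}
\def\dd{\xrightarrow[n]{(d)}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Rigidity of the multiplicative coalescent.\\ Application to high-dimensional percolation in a box.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bond percolation in the box $[-n,n]^d$ with free boundary conditions, for $d\ge 11$. Let $V$ be the volume of the box. We prove that the phase transition takes place in a window of width $V^{-1/3}$ around a pseudocritical point, which exceeds $p_c(\Z^d)$ by the much larger amount $\Theta(n^{-2})$. In this window the largest clusters have size of order $V^{2/3}$, and their rescaled sizes converge, as a process, to the standard multiplicative coalescent. This confirms a prediction of the theory of finite-size scaling, and the critical behaviour in the box conjectured by Blanc-Renaudie and Nachmias.

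The proof uses neither translation invariance nor a small parameter. It rests on a rigidity property: if the merger rates between large clusters are merely comparable to the products of their masses, then the dynamics forces them to be asymptotically proportional to these products.
\end{abstract}

\section{Introduction}

In a stochastic coalescent, two clusters merge at a rate that depends only on their masses. When this rate is the product of the masses, one obtains the components of the random graph process, whose critical window is well understood. Aldous \cite{A} identified the limit of the component sizes and constructed the standard multiplicative coalescent. Aldous and Limic \cite{AL} classified all the versions of the multiplicative coalescent that start at time $-\infty$. Broutin and Marckert \cite{BM} proved convergence as a process, and showed that the whole evolution can be read from a single Brownian motion, as announced by Armend\'ariz \cite{Ar}.

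As recalled in \cite{BM}, such models ignore the positions of the particles. The simplest coalescent that keeps them is bond percolation on a finite piece of $\Z^d$. If the edges open at independent exponential times, two clusters merge at a rate equal to the number of edges between them, which depends on their shapes and locations. One would like to know whether the multiplicative coalescent still describes the phase transition. This can only be expected in high dimension, and the answer is sensitive to the boundary conditions.

\medskip\noindent\textsc{Periodic boundary conditions.}\
On a high-dimensional torus with $V$ vertices, Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} found a window of width $V^{-1/3}$ in which the largest cluster has order $V^{2/3}$. Heydenreich and van der Hofstad \cite{HH} proved that it contains $p_c=p_c(\Z^d)$; see also \cite{HMS}. Convergence of the cluster sizes to Aldous' limit was obtained for the hypercube by Blanc-Renaudie, Broutin and Nachmias \cite{BBN}. Blanc-Renaudie and Nachmias \cite{BN} then obtained it for the torus, when $d$ is a large enough constant or the model is sufficiently spread out.

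\medskip\noindent\textsc{Free boundary conditions.}\
In a box of side $n$, Aizenman \cite{Ai} showed that the clusters at $p_c$ have size $O(n^4\log n)$, far below $V^{2/3}$. Whether random graph asymptotics are specific to the torus has been much discussed in physics. Kenna and Berche \cite{KB} predict that they reappear in the box at a \emph{pseudocritical} point above $p_c$. Liu, Park and Slade \cite{LPS} conjecture that the same universal behaviour holds in a shifted window, as was proved for the hierarchical $|\varphi|^4$ model in \cite{MPS}. Blanc-Renaudie and Nachmias \cite[Section 1.1]{BN} suggest that Aldous' limit should appear in the box at some parameter larger than $p_c$. Our main result, Theorem~\ref{thm:box}, establishes this, with convergence as a process.

There are two obstacles. First, the window lies in the supercritical phase of $\Z^d$, so the usual comparison with the infinite lattice gives no useful bound on the two-point function. (See \cite{GHL} for recent work on the slightly supercritical phase, which is not used here.) Second, the box is not transitive, so there is no reason for a large cluster to be spread uniformly.

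\medskip\noindent\textsc{Rigidity.}\
We never compute the merger rates. We only show that they are comparable to the products of the masses, and we let the dynamics do the rest. When two clusters merge, their rates towards a third one add up, so the ratio of rate to product of masses gets averaged. A coalescent that starts at time $-\infty$ has gone through infinitely many rounds of averaging, and this ratio must be constant.

Viewing critical clusters as aggregates of barely subcritical ones is the approach of \cite{BBSW,BBN}. The idea that the Frobenius distance between the matrix of rates and a matrix of rank one contracts along the evolution is due to Blanc-Renaudie and Nachmias \cite{BN}, who prove it on the torus through successive rounds of sprinkling and sharp subcritical estimates. Here the contraction comes from two exact supermartingales, which need only bounds up to constants. The classification of \cite{AL} then identifies the limit, and no sharp asymptotics for the lattice model are required.

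\section{Main results about percolation and the multiplicative coalescent}\label{sec:results}

Let $\ell^2_\downarrow$ be the space of non-increasing, non-negative, square-summable sequences, and $\D(\R,\ell^2_\downarrow)$ the associated Skorokhod space. Let $\mathsf B$ be a Brownian motion, and let $\bg(\lambda)=(\gamma_i(\lambda))_{i\ge1}$ be the sorted lengths of the excursions of $x\mapsto \mathsf B(x)+\lambda x-x^2/2$ above its running minimum. By \cite{BM}, $(\bg(\lambda))_{\lambda\in\R}$ is a version of the standard multiplicative coalescent.

We consider the nearest-neighbour lattice $\Z^d$, and write $|x|=\|x\|_\infty$ and $\br x=|x|\vee1$. We assume that
\begin{equation}\label{eq:T}
d>6\qquad\text{and}\qquad \P_{p_c}(0\lr x)\asymp\br x^{2-d}.
\end{equation}
This holds for every $d\ge11$ \cite{Ha,FH}. Let $\Lambda=[-n,n]^d\cap\Z^d$ and $V=|\Lambda|$. The \emph{box} is the subgraph of $\Z^d$ induced by $\Lambda$. We use the standard monotone coupling of all values of $p$. Let $\C_1(p),\C_2(p),\dots$ be the clusters sorted by decreasing size, and let $\chi(p)=V^{-1}\E\sum_i|\C_i(p)|^2$ be the susceptibility.

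\begin{theo}\label{thm:box}
Assume \eqref{eq:T} and consider percolation in the box. There are deterministic sequences with
\[p_n-p_c\asymp n^{-2},\qquad a_n\asymp1,\qquad b_n\asymp 1,\]
such that, setting $p_n(\lambda)=p_n+b_n\lambda V^{-1/3}$, we have in $\D(\R,\ell^2_\downarrow)$
\begin{equation}\label{eq:main}
\Big(\big(a_nV^{-2/3}|\C_i(p_n(\lambda))|\big)_{i\ge1}:\lambda\in\R\Big)\dd\big(\bg(\lambda):\lambda\in\R\big).
\end{equation}
\end{theo}

Since $d>6$, the shift $n^{-2}$ is much larger than the width $V^{-1/3}$. The next statement describes what happens between $p_c$ and the window, and shows that the susceptibility has the same profile as in the random graph.

\begin{cor}\label{cor}
In the setting of Theorem~\ref{thm:box}:
\begin{itemize}
\item[(a)] $\chi(p)\asymp(p_n-p+V^{-1/3})^{-1}$ uniformly for $p_c\le p\le p_n$;
\item[(b)] $a_n^2V^{-1/3}\chi(p_n(\lambda))\to\E\|\bg(\lambda)\|_2^2$ for every $\lambda\in\R$;
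\item[(c)] in probability, $V^{-2/3}|\C_1(p)|$ tends to $0$ if $V^{1/3}(p-p_n)\to-\infty$, and to $\infty$ if $V^{1/3}(p-p_n)\to+\infty$.
\end{itemize}
\end{cor}

The same proof covers the torus $(\Z/(2n+1)\Z)^d$, whose vertex set we identify with $\Lambda$.

\begin{theo}\label{thm:torus}
Assume \eqref{eq:T}. On the torus, \eqref{eq:main} holds for some $a_n,b_n\asymp1$ and $p_n=p_c+O(V^{-1/3})$.
\end{theo}

\begin{note}
We do not prove that $a_n$, $b_n$ or $n^2(p_n-p_c)$ converge, and we do not study distances inside the clusters. On the torus, \cite{BN} also identifies the constants; Theorem~\ref{thm:torus} adds the range $d\ge11$ and the convergence as a process. The only high-dimensional inputs to Theorem~\ref{thm:box} are the estimates \eqref{eq:HMS} and \eqref{eq:CH} below, so its proof also applies to spread-out lattices that satisfy them.
\end{note}

Both theorems follow from a general criterion. Consider a sequence of graphs, indexed by $n$, with $V\to\infty$ vertices and degrees at most a constant $\Delta$. Give the edges i.i.d.\ exponential weights of mean one, and call an edge open at level $\beta$ if its weight is at most $\beta$; thus $p=1-e^{-\beta}$. Fix a sequence $\beta_*=\beta_*(n)$ bounded away from zero. \emph{Time} $t\in\R$ refers to the level $\beta_*+tV^{-1/3}$. For disjoint vertex sets $A,B$, let $e(A,B)$ be the number of edges between them, and set
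\[m_A=V^{-2/3}|A|,\qquad K_{AB}=V^{-1/3}e(A,B).\]
Then distinct clusters $A,B$ merge at rate $K_{AB}$. Let $\C_t(x)$ be the cluster of $x$ at time $t$, let $X^n(t)$ be the sorted sequence of the cluster masses $m_A$, and let $\sigma_r(t)=\sum_Am_A^r$. Sums over $A\ne B$ run over ordered pairs of distinct clusters. The hypotheses are as follows.
\begin{itemize}
\item[(H1)] There is a non-decreasing $\varphi:\R\to(0,\infty)$ such that, for each $t$, $\max_x\E|\C_t(x)|\le\varphi(t)V^{1/3}$ for $n$ large. Moreover there are $c,C>0$ with $\varphi(t)\le C/|t|$ and $\liminf_n\E\sigma_2(t)\ge c/|t|$ for all $t\le-1$.
\item[(H2)] For each $t$, $\ \lim_{\delta\to0}\limsup_nV^{-1/3}\max_x\E\big[|\C_t(x)|;\,|\C_t(x)|<\delta V^{2/3}\big]=0$.
\item[(H3)] There is a constant $C_1$ such that for each $t$ and $\delta>0$, with probability tending to one, $K_{AB}\le C_1m_Am_B$ for all distinct clusters $A,B$ of mass at least $\delta$ at time $t$.
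\item[(H4)] For each $\eps>0$ there is $\eta>0$ such that, at every time $t\le-1$,
\[\limsup_n\E\sum_{A\ne B}m_A^2m_B^2\,\1\{K_{AB}\le\eta m_Am_B\}\le\eps t^{-2}.\]
\end{itemize}

\begin{theo}\label{thm:crit}
Under (H1)--(H4), there are deterministic $(a_n,b_n,\tau_n)$ in a compact subset of $(0,\infty)^2\times\R$ such that $(a_nX^n(\tau_n+b_n\lambda))_{\lambda\in\R}$ converges in distribution to $\bg$ in $\D(\R,\ell^2_\downarrow)$.
\end{theo}

Section~\ref{sec:rigid} contains the contraction argument, and Theorem~\ref{thm:crit} is proved in Section~\ref{sec:crit}. We locate the window and check (H1)--(H2) in Section~\ref{sec:window}, and we check (H3)--(H4) in Section~\ref{sec:contacts}. The remaining proofs are in Section~\ref{sec:end}.

\medskip\noindent\textsc{Notation and standard tools.}\
Let $J$ be the adjacency matrix and $T(x,y)=T_\beta(x,y)=\P(x\lr y)$ the two-point matrix at the level under consideration. Let $\bchi=\max_x\sum_yT(x,y)$. Inequalities between matrices are entrywise, and $f(A)=\sum_{x\in A}f(x)$. By the BK inequality we mean the bound on the probability of disjoint occurrence, which holds for arbitrary events of a finite product space \cite{R}. It gives the tree-graph bounds \cite{AN}: for $f\ge0$,
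\begin{equation}\label{eq:tree}
\E[f(\C(x));x\lr y]\le\sum_wT(x,w)T(w,y)\,Tf(w),\qquad \E|\C(x)|^r\le C(r)\,\bchi^{\,2r-1}.
\end{equation}
Given that a set is a cluster, the edges that do not touch it form an independent percolation, which is dominated by percolation on the whole graph. We refer to this as \emph{conditioning on a cluster}.

\section{Coalescents whose rates add up}\label{sec:rigid}

Consider finitely many particles $a$, with masses $m_a>0$, and symmetric rates satisfying
\begin{equation}\label{eq:dom}
K_{aa}=0,\qquad 0\le K_{ab}\le C_1m_am_b .
\end{equation}
For sets of particles $A$ and $B$, possibly equal, put $m_A=\sum_{a\in A}m_a$ and $K_{AB}=\sum_{a\in A,b\in B}K_{ab}$. Thus $K_{AB}\le C_1m_Am_B$. We start at time $s$ from the partition into singletons, and distinct blocks $A,B$ merge at rate $K_{AB}$. Let $\cL$ be the generator of this finite Markov chain.

The following quantities are functions of the current partition. Let $m=(m_A)$ be the vector of block masses, $m_{\max}$ its largest entry, and $\sigma_2=\|m\|_2^2$. Let $\theta$ be the largest eigenvalue of the matrix $K=(K_{AB})$, and let $K'$ be $K$ with its diagonal set to zero. Define
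\[\theta_1=\max_{\|f\|_2=1}\br{f,K'f},\qquad\theta_\perp=\max_{\|f\|_2=1,\ f\perp m}\br{f,K'f},\qquad \sg=\theta_1-\theta_\perp\ge0,\]
with $\theta_\perp=0$ if there is one block. Since the entries are non-negative, $\theta_1\le\theta$. We measure the failure of multiplicativity by
\[\sw=\min_{y}\sum_{A\ne B}(K_{AB}-m_Ay_B)^2\ \le\ C_1^2\sigma_2^2,\]
where $y$ ranges over all real vectors indexed by the blocks.

\subsection{Two supermartingales}

\begin{lem}\label{lem:w}
We have $\cL\sw\le(2\theta-\sg)\sw$.
\end{lem}
\begin{proof}
Take an optimal $y$ and put $W_{AB}=(K_{AB}-m_Ay_B)\1\{A\ne B\}$. Optimality in $y_B$ says that the column $W_{\cdot B}$ is orthogonal to $m$. When $A$ and $A'$ merge, give the value $y_A+y_{A'}$ to the new block. The resulting matrix is obtained from $W$ by adding two rows, adding two columns, and erasing the new diagonal entry. So $\sw$ increases by at most $2\sum_B(W_{AB}W_{A'B}+W_{BA}W_{BA'})$. Multiplying by $K_{AA'}$ and summing over unordered pairs,
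\[\cL\sw\le\sum_B\br{W_{\cdot B},K'W_{\cdot B}}+\sum_B\br{W_{B\cdot},K'W_{B\cdot}}\le(\theta_\perp+\theta_1)\sw\le(2\theta-\sg)\sw.\qedhere\]
\end{proof}

\begin{lem}\label{lem:theta}
Mergers do not decrease $\theta$. If $\theta>0$, then $\theta\,\cL(1/\theta)\le-\theta+5C_1m_{\max}\sigma_2^{1/2}$.
\end{lem}
\begin{proof}
Let $f\ge0$ be a unit vector with $Kf=\theta f$. When $A$ and $A'$ merge, give the value $f_A+f_{A'}$ to the new block, and write $v=f_Af_{A'}$. The new vector has squared norm $1+2v$. Its quadratic form for the new matrix is $\br{\tilde f,K\tilde f}$, where $\tilde f=f+f_{A'}\delta_A+f_A\delta_{A'}$. This is at least $\theta(1+4v)$. Hence the new eigenvalue $\tilde\theta$ satisfies
\[\frac\theta{\tilde\theta}-1\le-\frac{2v}{1+4v}\le\min(0,-2v+8v^2).\]
Summing with the rates over unordered pairs gives
\[\theta\,\cL(1/\theta)\le-\sum_{A\ne A'}K_{AA'}f_Af_{A'}+4\theta\max_Af_A^2\le-\theta+\max_AK_{AA}+4\theta\max_Af_A.\]
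Finally $K_{AA}\le C_1m_{\max}^2$ and $\theta f_A=(Kf)_A\le C_1m_{\max}\sigma_2^{1/2}$.
\end{proof}

Thus $\sw$ grows more slowly than $\theta^2$, by the amount $\sg$, up to an error that is small when the masses are small.

\begin{pro}\label{pro:contract}
Assume $\theta(s)>0$. For $t\ge s$ and $M\ge1$, with probability at least $1-2/M$,
\[\frac{\sw(t)}{\theta(t)^2}\le M^3\,\frac{\sw(s)}{\theta(s)^2}\,\exp\bigg(10C_1\int_s^tm_{\max}(u)\sigma_2(u)^{1/2}du-\int_s^t\sg(u)\,du\bigg).\]
\end{pro}
\begin{proof}
By Lemmas~\ref{lem:w} and~\ref{lem:theta}, the processes
\[N_1(t)=\sw(t)\exp\Big(-\int_s^t(2\theta-\sg)\Big),\qquad N_2(t)=\frac1{\theta(t)}\exp\Big(\int_s^t(\theta-5C_1m_{\max}\sigma_2^{1/2})\Big)\]
are non-negative supermartingales. Apply Markov's inequality to each of them and consider $N_1N_2^2$.
\end{proof}

\subsection{A lower bound on the gap}

Let $\pi(A)=m_A^2/\sigma_2$, and let $k(A,B)=K'_{AB}/(m_Am_B)$. Define
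\begin{equation}\label{eq:q}
q(\eta)=\pi\otimes\pi\big(\{(A,B):k(A,B)\le\eta\}\big).
\end{equation}
The diagonal is included in this set.

\begin{lem}\label{lem:gap}
Let $\eta_0,\eta>0$ and $M_0=8C_1/\eta_0$. If $q(\eta_0)\le1/2$ and $q(\eta)\le1/(8M_0^4)$, then $\theta\ge\eta_0\sigma_2/2$ and $\sg\ge\sigma_2\min\{\eta_0/4,\ \eta/(2M_0^2)\}$.
\end{lem}
\begin{proof}
View $k$ as an integral operator on $L^2(\pi)$. The substitution $f_A=m_A\phi(A)/\sqrt{\sigma_2}$ shows that $\lambda_1=\theta_1/\sigma_2$ is the maximum of $\br{\phi,k\phi}_\pi$ over unit vectors, and that $\lambda_\perp=\theta_\perp/\sigma_2$ is the maximum over unit vectors of mean zero. Taking $\phi=1$ gives $\lambda_1\ge\eta_0/2$. We may therefore assume that $\lambda_\perp>\eta_0/4$.

Let $\phi$ attain $\lambda_\perp$. Then $\lambda_\perp\phi=k\phi-\pi(k\phi)$, and $|k\phi|\le C_1$, so $|\phi|\le M_0$. It follows that $\pi(\phi_+)=\pi(\phi_-)=\pi(|\phi|)/2\ge1/(2M_0)$. Hence
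\[\lambda_1-\lambda_\perp\ge\br{|\phi|,k|\phi|}_\pi-\br{\phi,k\phi}_\pi=4\br{\phi_+,k\phi_-}_\pi\ge4\eta\Big(\frac1{4M_0^2}-M_0^2q(\eta)\Big)\ge\frac\eta{2M_0^2}.\qedhere\]
\end{proof}

\section{Convergence to the standard coalescent: Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

We assume (H1)--(H4). Conditioning on a cluster gives $\E\sum_{A\ne B}m_A^rm_B^r\le(\E\sigma_r)^2$. Together with \eqref{eq:tree}, this yields, for every integer $r\ge2$, every $t$ and $n$ large,
\begin{equation}\label{eq:mom}
\E\sigma_r(t)\le C(r)\varphi(t)^{2r-3},\qquad\operatorname{Var}\sigma_r(t)\le\E\sigma_{2r}(t).
\end{equation}

\subsection{Removing the small clusters}

Fix $s<t$ and $\delta>0$. A cluster at time $s$ is \emph{heavy} if its mass is at least $\delta$, and \emph{light} otherwise. The \emph{$\delta$-process} is the percolation process, from time $s$ on, on the subgraph induced by the union of the heavy clusters. We mark its quantities with a superscript $\delta$, and set $\C^\delta_u(x)=\varnothing$ if $x$ is in a light cluster.

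Let $\mathcal G$ be the event that the heavy clusters satisfy \eqref{eq:dom}. By (H3), $\P(\mathcal G)\to1$. On $\mathcal G$, given the history up to time $s$, the $\delta$-process is a chain of the type studied in Section~\ref{sec:rigid}.

For a cluster $A$ at time $u\ge s$, let $A^\circ$ be a largest cluster of the $\delta$-process contained in $A$, or $\varnothing$ if there is none. We write $\lim^*$ for $\limsup_{\delta\to0}\limsup_{n\to\infty}$, and $Z=o_*(1)$ if $\lim^*\P(|Z|>\eps)=0$ for all $\eps>0$.

\begin{lem}\label{lem:trunc}
Both $\sup_{u\in[s,t]}(\sigma_2(u)-\sigma_2^\delta(u))$ and $\sup_{u\in[s,t]}\|X^n(u)-X^{n,\delta}(u)\|_2$ are $o_*(1)$. Moreover, at each fixed time $u\in[s,t]$,
\begin{equation}\label{eq:core}
\sum_Am_A(m_A-m_{A^\circ})=o_*(1),\qquad\sum_{A\ne B}m_Am_B(K_{AB}-K_{A^\circ B^\circ})=o_*(1).
\end{equation}
\end{lem}
\begin{proof}
Let $N(x)=\bigcup_{u\in[s,t]}(\C_u(x)\setminus\C_u^\delta(x))$. If $y\in N(x)$, some self-avoiding path from $x$ to $y$ is open at time $t$ and visits a light cluster $D$. Keep the parts of this path before its first visit to $D$ and after its last visit. Given that $D$ is a cluster at time $s$, each edge leaving $D$ is open at time $t$ with probability at most $h=(t-s)V^{-1/3}$. With $T$ and $\bchi$ taken at time $t$, the BK inequality gives
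\begin{align*}
\E|N(x)|&\le\sum_D\P(D\text{ is a light cluster})\,\big(\1_D+hTJ\1_D\big)(x)\,|D|\,(1+h\Delta\bchi)\\
&\le(1+h\Delta\bchi)^2\max_z\E\big[|\C_s(z)|;|\C_s(z)|<\delta V^{2/3}\big].
\end{align*}
By (H1) and (H2), $\lim^*V^{-1/3}\max_x\E|N(x)|=0$.

The first claim follows since $\sigma_2(u)-\sigma_2^\delta(u)\le V^{-4/3}\sum_x|N(x)|$. The second follows from the inequality $\|X^n-X^{n,\delta}\|_2^2\le\sigma_2-\sigma^\delta_2$, which holds for the components of any graph and any subgraph \cite[Lemma 17]{A}. The first sum in \eqref{eq:core} is at most $\sigma_2-\sigma_2^\delta$, because $\sigma_2^\delta\le\sum_Am_Am_{A^\circ}$.

If $x\in A\setminus A^\circ$, then $|\C_u(x)\setminus\C_u^\delta(x)|\ge|A|/2$. So the second sum in \eqref{eq:core} is at most
\[4V^{-5/3}\sum_{x,y}J(x,y)\,|\C_u(x)\setminus\C_u^\delta(x)|\,|\C_u(y)|\,\1\{x\nlr y\}.\]
Condition on $\C_u(x)$ and on the weights of its edges, which determine $\C_u^\delta(x)$. The expectation is then at most $4\Delta\varphi(t)V^{-1/3}\max_x\E|N(x)|$.
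\end{proof}

\subsection{The rates are asymptotically multiplicative}

For distinct clusters write $k(A,B)=K_{AB}/(m_Am_B)$. Let $\nu_n(t)$ be the minimum of $C_1$ and the value of $k$ on the two largest clusters at time $t$ (and $\nu_n(t)=0$ if there is a single cluster).

\begin{pro}\label{pro:mult}
For every $t$ and $\alpha>0$, the maximum of $|k(A,B)-\nu_n(t)|$ over distinct clusters of mass at least $\alpha$ at time $t$ tends to zero in probability.
\end{pro}
\begin{proof}
We run the $\delta$-process from a time $s$ that will be sent to $-\infty$.

\emph{Step 1.} We claim that there is $c>0$ such that, for every $\eps>0$, there are $\eta>0$ and $u_0\ge1$ with
\begin{equation}\label{eq:step1}
{\lim}^*\,\P\big(\sigma^\delta_2(u)<c/|u|\ \text{ or }\ q^\delta_u(\eta)>\eps\big)\le\eps\qquad\text{whenever }s\le u\le-u_0.
\end{equation}
Here $q_u$ and $q^\delta_u$ are defined by \eqref{eq:q}, at time $u$, for the full process and the $\delta$-process. By (H1), \eqref{eq:mom} and Chebyshev's inequality, $\limsup_n\P(\sigma_2(u)<2c/|u|)\le C|u|^{-3}$ for a suitable $c$. Next,
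\[\sigma_2^2\,q_u(2\eta)=\sigma_4+\sum_{A\ne B}m_A^2m_B^2\1\{k(A,B)\le2\eta\}.\]
By \eqref{eq:mom} and (H4), the expectation of this is an arbitrarily small multiple of $u^{-2}$ if $\eta$ is small and $u_0,n$ are large. So the full process satisfies the analogue of \eqref{eq:step1}, with $2c$, $2\eta$ and $\eps/2$ in place of $c$, $\eta$ and $\eps$.

To transfer this to the $\delta$-process, note that if $k(A,B)>2\eta$ and $K_{A^\circ B^\circ}\le\eta m_{A^\circ}m_{B^\circ}$, then $\eta m_Am_B\le K_{AB}-K_{A^\circ B^\circ}$. Also
\[\sum_{A,B}(m_A^2m_B^2-m_{A^\circ}^2m_{B^\circ}^2)\le4\sigma_2\sum_Am_A(m_A-m_{A^\circ}).\]
Thus \eqref{eq:core} gives $(\sigma_2^\delta)^2(1-q_u^\delta(\eta))\ge\sigma_2^2(1-q_u(2\eta))-o_*(1)$. Since $\sigma_2^\delta=\sigma_2-o_*(1)$, we obtain \eqref{eq:step1}.

\emph{Step 2.} Fix $\eps>0$. Use \eqref{eq:step1} once to choose the constant $\eta_0$ of Lemma~\ref{lem:gap}, and once more to choose $\eta$. We get $\zeta>0$ and $u_0\ge|t|+1$, independent of $s$, such that for all $s\le u\le-u_0$,
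\[{\lim}^*\,\P\big(\mathcal G^c,\ \text{ or }\ \theta^\delta(u)\le\zeta\sigma_2^\delta(u),\ \text{ or }\ \sg^\delta(u)<\zeta/|u|\big)\le\eps.\]
Taking $u=s$ shows that $\sw^\delta(s)/\theta^\delta(s)^2\le C_1^2/\zeta^2$, except on an event of limiting probability at most $\eps$. Now integrate against $du/|u|$, and use the reverse Fatou lemma and Markov's inequality. Except on an event of limiting probability at most $2\eps$, we have
\[\int_s^t\sg^\delta(u)\,du\ge\frac\zeta2\log\frac{|s|}{u_0}.\]
The other terms in Proposition~\ref{pro:contract} are tight, uniformly in $s$ and $\delta$. Indeed $\theta^\delta(t)\le C_1\sigma_2(t)$ on $\mathcal G$. Also $m^\delta_{\max}\le\sigma_3^{1/3}$, so H\"older's inequality and \eqref{eq:mom} give
\[\limsup_n\E\int_s^tm^\delta_{\max}(\sigma^\delta_2)^{1/2}\,du\le C\int_{-\infty}^t\varphi(u)^{3/2}du<\infty.\]
Proposition~\ref{pro:contract} therefore yields $\lim_{s\to-\infty}\lim^*\P(\sw^\delta(t)>\eps')=0$ for every $\eps'>0$.

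\emph{Step 3.} Let $A,A',B$ be distinct clusters of mass at least $\alpha$ at time $t$. By \eqref{eq:core} and the definition of $\sw$, uniformly over such triples,
\[|k(A,B)-k(A',B)|\le8\alpha^{-2}\sw^\delta(t)^{1/2}+o_*(1).\]
The left side depends on neither $s$ nor $\delta$, so its maximum tends to zero in probability. Since $k$ is symmetric, one can go from any pair to any other by at most two such changes of one element. By (H3), the truncation at $C_1$ in the definition of $\nu_n(t)$ has no effect.
\end{proof}

\subsection{Identification of the limit}

We use two known results. The first is that the multiplicative coalescent is a Feller process on $\ell^2_\downarrow$ \cite[Proposition 5]{A}. The second is the classification of Aldous and Limic \cite[Theorems 2--4]{AL}. Every multiplicative coalescent $(Y(t))_{t\in\R}$ is a mixture of constant processes and of processes indexed by parameters $(\kappa,\tau,\mathbf c)$. For the latter, almost surely as $s\to-\infty$,
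\begin{equation}\label{eq:AL}
s+\frac1{\|Y(s)\|_2^{2}}\to\tau,\qquad|s|Y_j(s)\to c_j,\qquad|s|^3\|Y(s)\|_3^3\to\kappa+\sum_jc_j^3.
\end{equation}
If $\mathbf c=0$, then $\kappa>0$ and the process is distributed as $t\mapsto\kappa^{-1/3}\bg(\kappa^{-2/3}(t-\tau))$.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
\emph{Tightness and dynamics.} Fix $s$. By (H1) and (H2), $X^n(s)$ is tight in $\ell^2_\downarrow$. Suppose that $(X^n(s),\nu_n(s))$ converges in distribution to $(X(s),\nu(s))$ along a subsequence. For all but countably many $\delta$, the finitely many heavy masses converge, and so do their rates by Proposition~\ref{pro:mult}. Thus $X^{n,\delta}$ converges on $[s,\infty)$ to the multiplicative coalescent run at speed $\nu(s)$ from the entries of $X(s)$ that exceed $\delta$.

The approximation in Lemma~\ref{lem:trunc} is locally uniform in time, so $X^n$ is tight on $[s,\infty)$. By the Feller property, its limit is the multiplicative coalescent of speed $\nu(s)$ started from $X(s)$. The same argument applies jointly with any variables determined by the history up to time $s$.

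Every subsequence therefore has a further subsequence along which $(X^n,(\nu_n(-j))_{j\ge1})$ converges to some $(X,(\nu(-j))_{j\ge1})$, with $X\in\D(\R,\ell^2_\downarrow)$. Given $(X(u))_{u\le-j}$ and $(\nu(-i))_{i\ge j}$, the process $X$ evolves after time $-j$ as a multiplicative coalescent of speed $\nu(-j)$.

Let $S_r(s)=\|X(s)\|_r^r$ and $\mu_r(s)=\E S_r(s)$. By uniform integrability, (H1) and \eqref{eq:mom} pass to the limit. So for $s\le-1$, with constants independent of the subsequence,
\begin{equation}\label{eq:limmom}
\mu_2(s)\asymp|s|^{-1},\quad\mu_3(s)\le C|s|^{-3},\quad\operatorname{Var}S_2(s)\le\mu_4(s)\le C|s|^{-5},\quad\operatorname{Var}S_3(s)\le C|s|^{-9}.
\end{equation}

\emph{The speed is constant in time.} Let $i>j$. The rates of the $\delta$-process started at time $-i$ add up, so they remain equal to $(\nu_n(-i)+o_*(1))m_Am_B$ at all later times. By \eqref{eq:core}, $\nu(-i)=\nu(-j)$ almost surely on $\{X_2(-j)>0\}$. These events increase with $j$. Their probabilities tend to one, because $S_4(s)<S_2(s)^2$ with probability tending to one by \eqref{eq:limmom}. Hence $\nu=\lim_j\nu(-j)$ exists almost surely. When $X_2(-j)=0$, the speed after time $-j$ is irrelevant. So, given $\nu$, the process $X$ is a multiplicative coalescent of speed $\nu$ on $\R$.

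As $s\to-\infty$, $S_2(s)$ tends to zero in probability and is positive with probability tending to one. Thus $X$ is almost surely not constant. In particular $\nu>0$, and $Y=\sqrt\nu X$ is a multiplicative coalescent that satisfies \eqref{eq:AL}, with parameters that are a priori random.

\emph{The parameters are deterministic.} By \eqref{eq:limmom}, the four quantities
\[|s|S_4^{1/4},\qquad|s|(S_2-\mu_2),\qquad S_2^{-1}-\mu_2^{-1},\qquad|s|^3(S_3-\mu_3)\]
tend to zero in probability as $s\to-\infty$. Comparing with \eqref{eq:AL}, we find in turn that $\mathbf c=0$ and that
\[\nu^{-1}=\lim|s|\mu_2(s),\qquad\tau=\lim\big(s+(\nu\mu_2(s))^{-1}\big),\qquad\kappa=\nu^{3/2}\lim|s|^3\mu_3(s)\]
are deterministic. Therefore $X$ is distributed as $t\mapsto a^{-1}\bg((t-\tau)/b)$, with $a=\nu^{1/2}\kappa^{1/3}$ and $b=\kappa^{2/3}$.

\emph{The parameters lie in a fixed compact set.} By \eqref{eq:limmom}, $\nu\asymp1$ and $\kappa\le C$, so $a\le C$. By \eqref{eq:limmom} and (H2), there are $s_0$ and $\eps>0$, independent of the subsequence, such that with probability at least $1/2$ we have $X_1(s_0)\ge\eps$ and $\|X(s_0)\|_2\le1/\eps$. Put $\lambda_0=(s_0-\tau)/b$.

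Since $\gamma_1(\lambda)/\|\bg(\lambda)\|_2\to0$ as $\lambda\to-\infty$, the number $\lambda_0$ is bounded below. Since $\|\bg(\lambda)\|_2\to\infty$ as $\lambda\to+\infty$ and $a\le C$, it is bounded above. Since $\|\bg(\lambda)\|_2$ is positive and non-decreasing in $\lambda$, it follows that $a$ is bounded below. Hence so are $\kappa$ and $b$, and $\tau=s_0-b\lambda_0$ is bounded.

To conclude, choose $(a_n,b_n,\tau_n)$ in this compact set so as to minimise, up to $1/n$, the Prokhorov distance between the laws of $X^n$ and of $a_n^{-1}\bg((\cdot-\tau_n)/b_n)$. We have shown that this distance tends to zero. Scalings and affine time changes act in a jointly continuous way on $\D(\R,\ell^2_\downarrow)$, so the theorem follows by passing to subsequences along which $(a_n,b_n,\tau_n)$ converges.
\end{proof}

\section{Locating the critical window}\label{sec:window}

From now on we assume \eqref{eq:T}, the graph is the box or the torus, and $n$ is large. On the torus, $|x-y|$ denotes the quotient distance. We often use that $n^2=o(V^{1/3})$. Define $\beta_c$ by $p_c=1-e^{-\beta_c}$, and set
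\[\beta_0=\beta_c-n^{-2},\qquad T_0=T_{\beta_0},\qquad G(x,y)=\br{x-y}^{2-d}\quad(x,y\in\Lambda).\]
We now regard $\chi$ as a function of $\beta$. The row sums of $G$ are at most $Cn^2$, and $JG,GJ\le CG$. We also have the standard convolution bounds
\begin{equation}\label{eq:conv}
G^2(x,y)\le C\br{x-y}^{4-d}\le Cn^2G(x,y),\quad G^3(x,y)\le C\br{x-y}^{6-d},\quad G^d(x,y)\le Cn^{2d}/V.
\end{equation}
The last one is Young's inequality, with all $d$ factors in $\ell^{d/(d-1)}$.

In this section $H\ge1$ is a parameter. \emph{Constants denoted by $c$ or $C$, with or without a numerical index, do not depend on $H$}, while $C_H$ may. How large $n$ must be may depend on $H$.

\subsection{The two-point function}

We rely on two results on $\Z^d$, both valid under \eqref{eq:T}. Hutchcroft, Michta and Slade \cite[Theorem 1.1]{HMS} proved that
\begin{equation}\label{eq:HMS}
\P_p(0\lr x)\le C\br x^{2-d}e^{-c(p_c-p)^{1/2}|x|},\qquad p\le p_c .
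\end{equation}
Chatterjee and Hanson \cite[Theorem 1.2]{CH} proved that for every $\xi\in(0,1)$ there is $c(\xi)>0$ with
\begin{equation}\label{eq:CH}
\P_{p_c}(x\lr y\text{ in the box})\ge c(\xi)\br{x-y}^{2-d},\qquad|x|,|y|\le(1-\xi)n .
\end{equation}

\begin{lem}\label{lem:input}
(a) We have $T_{\beta_c-H/n^2}\le CG_H$, where $G_H(x,y)=G(x,y)e^{-c\sqrt H|x-y|/n}$.

(b) For $\xi\in(0,1)$ there are $L,c_\xi>0$ such that any $x,y$ with $|x|,|y|\le(1-\xi)n$ are joined at level $\beta_0$ by an open path of length at most $Ln^2$, with probability at least $c_\xi n^{2-d}$.

In particular, $T_0\le CG$ and $\chi(\beta_0)\asymp n^2$.
\end{lem}
\begin{proof}
For the box, (a) follows from \eqref{eq:HMS}. On the torus, the two-point function is at most the sum of the two-point function of $\Z^d$ over all lifts of $y-x$ \cite{HH}. The nearest lift contributes at most $CG_H$. Its translate by $(2n+1)z$, for $z\ne0$, has norm at least $n|z|\ge|x-y|$. So the other lifts also contribute at most $CG_H$, after halving $c$.

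For (b) we work in the box, which is a subgraph of the torus. At $p_c$, the expected number of vertices on self-avoiding open paths from $x$ to $y$ is at most $C\br{x-y}^{4-d}$, by the BK inequality. So the probability that $x$ and $y$ are connected, but only by paths longer than $Ln^2$, is at most $C\br{x-y}^{2-d}/L$. For $L$ large this is at most half of the bound \eqref{eq:CH}. Given the configuration at $p_c$, an open path of length at most $Ln^2$ is also open at level $\beta_0$ with probability at least $e^{-CL}$.
\end{proof}

Cutting a path at its first edge that is closed at a lower level $\beta'$, the BK inequality gives
\begin{equation}\label{eq:sprinkle}
T_\beta\le T_{\beta'}+(\beta-\beta')\,T_{\beta'}JT_\beta,\qquad\beta'\le\beta .
\end{equation}
In our range of parameters, the series obtained by iterating \eqref{eq:sprinkle} need not converge. However, $d$ iterations already spread the endpoint over the whole box, and this is enough.

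\begin{lem}\label{lem:plateau}
For $\beta_0\le\beta\le\beta_c+H/n^2$, we have $\bchi\le C_H\chi$ and $T(x,y)\le CG(x,y)+C_H\chi/V$.
\end{lem}
\begin{proof}
With $h=\beta-\beta_0\le2H/n^2$, \eqref{eq:sprinkle} gives $T\le\sum_{j<d}h^j(T_0J)^jT_0+h^d(T_0J)^dT$. By \eqref{eq:conv},
\[T(x,y)\le CG(x,y)+C_Hn^{-2}\br{x-y}^{4-d}+\frac{C_H}V\sum_zT(z,y).\]
Summing over $y$ gives $\bchi\le C_H(n^2+\chi)\le C_H\chi$, which bounds the last term. The middle term is at most $G(x,y)$ when $C_H\br{x-y}^2\le n^2$. Otherwise it is at most $C_H'n^{2-d}\le C_H''\chi/V$.
\end{proof}

In the same range of $\beta$, consider a product of three matrices, each equal to $T$, $T_0$ or $G$, possibly with a bounded number of factors $J$ inserted. Bound each $T$ by Lemma~\ref{lem:plateau} and expand. A term that contains the constant matrix $C_H\chi/V$ is at most this constant times the maximal row sums of the other factors. So the $(x,y)$ entry of the product is at most
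\begin{equation}\label{eq:tri}
C\br{x-y}^{6-d}+C_H\chi^3/V,\qquad\text{and at most}\quad C\br{x-y}^{6-d}+C_H\chi^2n^2/V\ \text{ if some factor is $T_0$ or $G$}.
\end{equation}

\subsection{The growth of the susceptibility}

\begin{pro}\label{pro:window}
There are a constant $H$ and levels $\beta_*\in(\beta_0,\beta_c+(H-1)/n^2]$ such that
\[\chi(\beta)\asymp(\beta_*-\beta+V^{-1/3})^{-1}\qquad\text{uniformly for }\beta_0\le\beta\le\beta_*.\]
\end{pro}
\begin{proof}
We apply the method of Aizenman and Newman \cite{AN} to the largest eigenvalue $\rho=\rho(\beta)$ of $T$, rather than to $\chi$. This gives a differential inequality whose constant does not depend on $H$.

For now $H$ is arbitrary and $\beta\in[\beta_0,\beta_c+H/n^2]$. We have $\chi\le\rho\le\bchi\le C_H\chi$. Let $\psi\ge0$ be a unit vector with $T\psi=\rho\psi$, and put
\[D(u,v)=\E\big[\psi(\C(u))\,\psi(\C(v));\,u\nlr v\big].\]
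The function $\rho$ is locally Lipschitz. Since $\br{\psi,T\psi}=\E\sum_A\psi(A)^2$, at every point of differentiability
\begin{equation}\label{eq:rho}
\rho'=\br{\psi,T'\psi}=\sum_{u,v}J(u,v)D(u,v)\le\br{T\psi,JT\psi}\le2d\rho^2 .
\end{equation}
For a lower bound, let $R$ be a large integer, and split $\Lambda$ into rectangular cells with sides between $R$ and $2R$. Let $Q$ be the orthogonal projection that averages a function over each cell. Thus $0\le Q(u,v)\le R^{-d}\1\{|u-v|\le2R\}$.

\emph{Step 1: $\br{\psi,Q\psi}\ge c_0$, with $c_0$ independent of $H$ and $R$.} Apply \eqref{eq:sprinkle} with $\beta'=\beta_c-H/n^2$ to the vector $\psi$, and divide by $\rho\ge cn^2$. Lemma~\ref{lem:input}(a) gives $\psi\le CHn^{-2}G_H\psi$, and so $1\le CHn^{-2}\br{\psi,G_H\psi}$.

When $|x-y|\ge8R$ and $n\ge R\sqrt H$, moving $x$ and $y$ inside their cells changes $G_H(x,y)$ by a bounded factor. Hence $G_H(x,y)\le C(QG_HQ)(x,y)+\1\{|x-y|<8R\}$. The row sums of $G_H$ are at most $Cn^2/H$. Therefore
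\[1\le C\|Q\psi\|_2^2+CHR^dn^{-2}.\]
As $\|Q\psi\|_2^2=\br{\psi,Q\psi}$, the claim holds for $n$ large.

\emph{Step 2: a lower bound on $\sum QD$.} Given $\C(u)=A$, the BK inequality shows that the mean of $\psi(\C(v))\1\{v\notin A\}$ is at least $T\psi(v)-\sum_{z\in A}T(v,z)T\psi(z)$. Using \eqref{eq:tree},
\[\sum_{u,v}Q(u,v)D(u,v)\ge\rho^2\Big(\br{\psi,Q\psi}-\sum_{w,z}\psi(w)\psi(z)\,T(w,z)\,(TQT)(w,z)\Big).\]
The last sum is a quadratic form with a symmetric non-negative kernel. It is therefore at most the maximal row sum $\max_w(TQT^2)(w,w)$. Expand as for \eqref{eq:tri}, and bound $G$ and $Q$ by convolution kernels. This row sum is at most
\[CR^{-d}\sum_{|y|\le2R}\br y^{6-d}+C_H\chi^3/V\le CR^{6-d}+C_H\chi^3/V .\]
Fix $R$, independently of $H$, so that $CR^{6-d}\le c_0/4$, and let $\eps_H=c_0/(4C_H)$. Then $\sum QD\ge c_0\rho^2/2$ as long as $\chi^3\le\eps_HV$.

\emph{Step 3: from $Q$ to $J$.} For $u,v$ in the same cell, fix a lattice path between them inside the cell, of length at most $2dR$. On the event $\{x\lr u,\,v\lr y,\,u\nlr v\}$, open the edges of this path in order, and stop just before the edge that would connect $x$ to $y$. That edge now joins the distinct clusters of $x$ and $y$. If opening $i$ given edges maps an event $F$ into an event $F'$, then $\P(F)\le p^{-i}\P(F')$. Hence $D(u,v)$ is at most $C(R)$ times the sum of $D$ over the edges of the path, and $\sum QD\le C(R)\sum JD$.

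We have proved that $\rho'\ge c_1\rho^2$ as long as $\chi^3\le\eps_HV$, with $c_1$ independent of $H$. Also $\rho(\beta_0)\ge c_2n^2$. Now fix $H>1\vee(c_1c_2)^{-1}$. If $\chi^3$ stayed below $\eps_HV$ on $[\beta_0,\beta_0+H/n^2]$, then $1/\rho$ would become negative. So there is $\beta_*$ in this interval with $\chi(\beta_*)^3=\eps_HV$. Integrating $c_1\le-(1/\rho)'\le2d$ from $\beta$ to $\beta_*$ gives the result.
\end{proof}

From here on, $H$ and $\beta_*$ are fixed, constants may depend on $H$, and time is measured from $\beta_*$ as in Section~\ref{sec:results}. Since $\chi(\beta_0)\asymp n^2$, we have $\beta_*-\beta_0\asymp n^{-2}$. Hence Lemma~\ref{lem:plateau} applies at every fixed time $t$, for $n$ large.

\begin{lem}\label{lem:H12}
Conditions (H1) and (H2) hold.
\end{lem}
\begin{proof}
For $t\le0$, (H1) follows from Proposition~\ref{pro:window} and Lemma~\ref{lem:plateau}. For the rest we use the exploration martingale, in the spirit of \cite{AKN}. Let $F=|\C(x)|\wedge\ell$ for an integer $\ell\ge1$. Explore the cluster of $x$ edge by edge, until it is exhausted or $\ell$ vertices have been found. At most $2dF$ edges are examined. Let $Z$ be the sum of $\1\{e\text{ open}\}-p$ over these edges. Then $\frac d{dp}\E F=\E[FZ]/(p(1-p))$, $\ \E Z^2\le2d\,\E F$ and $\E F^2\le\ell\,\E F$. By the Cauchy--Schwarz inequality, $\frac d{d\beta}\E F\le C\sqrt\ell\,\E F$ near $\beta_c$. So, for $s<t$,
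\begin{equation}\label{eq:expl}
\E[|\C_t(x)|\wedge\ell]\le\exp\big(C(t-s)\sqrt\ell\,V^{-1/3}\big)\,\E|\C_s(x)|.
\end{equation}
Take $\ell=\lceil\delta V^{2/3}\rceil$ and $s=t-\delta^{-1/2}$. For $\delta$ small and $n$ large, the right side is at most $C\sqrt\delta\,V^{1/3}$. This gives (H2).

Now fix $t>0$. With $\ell=\lceil V^{2/3}\rceil$ and $s=0$, \eqref{eq:expl} gives $\E[|\C_t(x)|\wedge\ell]=O(V^{1/3})$. So the expected number of vertices in clusters of size at least $\ell$ is $O(V^{2/3})$. It follows that $M=\min\{j:\P(|\C_1|\ge j)\le1/e\}$ is $O(V^{2/3})$, where $\C_1$ is the largest cluster at time $t$. Hutchcroft's tightness theorem \cite[Theorem 2.2]{Hu} states that, on any finite graph,
\[\P(|\C(x)|\ge\alpha M)\le e^{1-\alpha/9}\,\P(|\C(x)|\ge M),\qquad\alpha\ge1 .\]
Thus $\E|\C_t(x)|\le C\,\E[|\C_t(x)|\wedge M]\le C(1+M/\ell)\,\E[|\C_t(x)|\wedge\ell]=O(V^{1/3})$, uniformly in $x$.
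\end{proof}

\section{Contacts between large clusters}\label{sec:contacts}

In this section the time $t$ is fixed, and $O(\cdot)$ may depend on all parameters other than $n$. By (H1), $\bchi=O(V^{1/3})$. So the entries bounded in \eqref{eq:tri} are $O(1)$, and the term $\chi^2n^2/V$ is $o(1)$.

An open edge is \emph{early} if it is open at level $\beta_0$, and \emph{late} otherwise. An edge is late with probability at most $h=Cn^{-2}$, where $C$ does not depend on $t$. We apply the BK inequality on the space $\{\text{closed},\text{early},\text{late}\}^{\text{edges}}$.

Both proofs below change a cluster by a piece that is long enough to cross the box but has negligible mass. For the upper bound we remove such a piece, and for the lower bound we attach one.

\subsection{The upper bound}

\begin{pro}\label{pro:H3}
Condition (H3) holds.
\end{pro}
\begin{proof}
Call $(m_A,m_B,K_{AB})$ the \emph{type} of the pair $(A,B)$. Let $\Pi_n$ be the mean counting measure of the types of the pairs of distinct clusters, on $(0,\infty)^2\times[0,\infty)$, with coordinates $(m,m',K)$. Let $I\subset(0,\infty)^3$ be a product of three compact intervals. For $\eps\in(0,1)$, let $I_\eps$ be obtained by multiplying their left endpoints by $1-\eps$. We claim that
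\begin{equation}\label{eq:upper}
\int_IK\,d\Pi_n\le C_2\int_{I_\eps}mm'\,d\Pi_n+o(1),
\end{equation}
with $C_2$ independent of $t$, $I$ and $\eps$.

The left side is $V^{-1/3}$ times the expected number of \emph{contacts}, that is, of ordered pairs $(x,y)$ of neighbours whose clusters $A,B$ are distinct and have type in $I$. Choose an open spanning tree in each cluster. For a contact $(x,y)$ and $z\in A$, follow the tree path from $x$ to $z$. If it has at least $d$ late edges, remove the $d$-th one from the tree, and let $S=S(x,z)$ be the part containing $x$. Otherwise let $S=A$. The contact is \emph{good} if, for some $z\in A$,
\[|S|\le\eps|A|\qquad\text{and}\qquad e(S,B)\le\eps\,e(A,B).\]

\emph{Good contacts.} Take such a $z$. Let $P$ be the tree path from $x$ towards $z$, stopped at the vertex $v$ that follows the $d$-th late edge. The edges of $P$ certify the event that some self-avoiding open path from $x$ to $v$ has exactly $d$ late edges and ends with a late edge. By the BK inequality and \eqref{eq:conv}, this event has probability at most $h^d(T_0J)^d(x,v)\le C/V$.

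However the edges of $P$ are modified, the cluster of $y$ is still $B$, and the cluster of $v$ lies between $A\setminus S$ and $A$. So the edges outside $P$ certify that $\C(v)$ and $\C(y)$ are distinct and have type in $I_\eps$. This event is not monotone, but Reimer's form of the BK inequality applies. The expected number of good contacts is therefore at most
\[\frac{2dC}V\sum_{v,y}\P\big(v\nlr y,\ (\C(v),\C(y))\text{ has type in }I_\eps\big)=2dC\,V^{1/3}\int_{I_\eps}mm'\,d\Pi_n .\]

\emph{Other contacts.} For a contact that is not good,
\[1\le\frac1{\eps|A||B|}\sum_{z\in A,\,z'\in B}\Big(\frac{|S(x,z)|}{|A|}+\frac{e(S(x,z),B)}{e(A,B)}\Big).\]
So the number of such contacts is $O(V^{-2}N_1+V^{-5/3}N_2)$. Here $N_1$ counts the tuples $(x,y,z,z',x')$ as above with $x'\in S(x,z)$, and $N_2$ counts the same tuples together with a neighbour $y'\in B$ of $x'$.

Let $w$ be the branch point of $x,x',z$ in the tree. Since $x'\in S(x,z)$, the tree path from $x$ to $w$ has fewer than $d$ late edges. The probability that such a path exists is at most $\sum_{j<d}h^j((T_0J)^jT_0)(x,w)\le CG(x,w)$. For $N_2$ we also use the branch point of $y,y',z'$ in $B$. The BK inequality gives
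\[\E N_1\le CVn^2\,\bchi^{\,3}=O(V^2n^2),\qquad\E N_2\le C\,\bchi^{\,2}\operatorname{Tr}(G\,TJT^2J)=O(V^{5/3}n^2).\]
For the trace we used that $TJT^2J$ has bounded entries, by \eqref{eq:tri}. The expected number of contacts that are not good is thus $O(n^2)=o(V^{1/3})$. This proves \eqref{eq:upper}.

\emph{Conclusion.} By conditioning on a cluster, $\int(mm')^2d\Pi_n$ and $\int mm'K\,d\Pi_n$ are bounded. So the restrictions of $\Pi_n$ to $\{m,m'\ge\delta\}$ have bounded mass and are tight. Suppose that (H3) fails with $C_1=2C_2$. Then some subsequential vague limit $\Pi$ has a point of its support at which $K\ge2C_2mm'$. Choose a small $I$ containing this point in its interior, with $\Pi(\partial I)=0$ and $K>C_2mm'$ on $I$. Letting $n\to\infty$ and then $\eps\to0$ in \eqref{eq:upper} gives $\int_I(K-C_2mm')\,d\Pi\le0$, a contradiction.
\end{proof}

\subsection{The lower bound}

\begin{pro}\label{pro:H4}
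Condition (H4) holds.
\end{pro}
\begin{proof}
Fix $t\le-1$, write $\varphi=\varphi(t)$, and let $\delta,\eta>0$. Put
\[F(A,B)=m_Am_B\,\1\{m_A,m_B\ge\delta,\ K_{AB}\le\eta m_Am_B\},\qquad\Phi=\E\sum_{A\ne B}m_Am_BF(A,B).\]
Let $\xi\in(0,1/4)$, with $L$ and $c_\xi$ as in Lemma~\ref{lem:input}(b), and let $R$ be a large integer. We shall prove that
\begin{equation}\label{eq:lower}
\limsup_n\Phi\le C\varphi^2\Big(\xi+c_\xi^{-1}\big(R^{6-d}+C(R,L)\,\eta\big)\Big),
\end{equation}
with constants independent of $t$, $\delta$ and $\eta$. This suffices. Indeed $\varphi\le C/|t|$, and we may choose $\xi$, then $R$, then $\eta$. The pairs containing a cluster of mass less than $\delta$ contribute at most $2\varphi\,\E\sum_Am_A^2\1\{m_A<\delta\}$ to (H4), which is negligible as $\delta\to0$ by (H2).

Let $\Lambda'=\{a:|a|\le(1-2\xi)n\}$, and let $\mathbf e$ be the first basis vector. Let $a,b\in\Lambda'$ lie in distinct clusters $A,B$. Write $x=a+R\mathbf e$ and $y=b+R\mathbf e$. Let $S_a$ and $S_b$ be the lattice segments from $a$ to $x$ and from $b$ to $y$. Put $U=A\cup B$ and $f=V^{-2/3}+V^{-1/3}J\1_B$, so that $f(D)=m_D+K_{DB}$ for $D$ disjoint from $B$. With $\eps_1=\min(\delta,\eta\delta^2)$, call $(a,b)$ \emph{clean} if
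\begin{itemize}
\item[(i)] $S_a\cap B=S_b\cap A=\varnothing$;
\item[(ii)] $x$ and $y$ are joined by an open path of length at most $Ln^2$ that avoids $U$;
\item[(iii)] $\sum_{w\in(S_a\cup S_b)\setminus U}f(\C(w))<\eps_1$.
\end{itemize}
Let $\mathcal N$ be the sum of $F(\C(a),\C(b))$ over the clean pairs. We estimate $\E\mathcal N$ in two ways.

\emph{Clean pairs are frequent.} Condition on $A$ and $B$, and realise the configuration outside $U$ as the restriction of an independent configuration $\omega'$ on the whole graph. With probability at least $c_\xi n^{2-d}$, $\omega'$ contains a path of early edges from $x$ to $y$ of length at most $Ln^2$. The pair is then clean unless (i) fails, or this path meets $U$, or (iii) fails for the clusters of $\omega'$. By the BK and Markov inequalities, the conditional probability that $(a,b)$ is clean is at least $c_\xi n^{2-d}-r_1-r_2-r_3$, where
\begin{align*}
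r_1&=T_0(x,y)\,\big(|S_a\cap B|+|S_b\cap A|\big),\qquad r_2=\sum_{z\in U}T_0(x,z)T_0(z,y),\\
r_3&=\eps_1^{-1}\sum_{w\in S_a\cup S_b}\Big(T_0(x,y)\,Tf(w)+\sum_zT_0(x,z)T_0(z,y)\,Tf(z)\Big).
\end{align*}
The two terms of $r_3$ correspond to whether an open path from $w$ avoids the early path, or leaves it for the last time at $z$.

We need to bound $\mathcal R_i=V^{-4/3}\sum_{a,b\in\Lambda'}\E\big[|\C(a)||\C(b)|\,r_i;\,a\nlr b\big]$. Conditioning on $\C(b)$ and using \eqref{eq:tree}, we have for every vertex $z$
\begin{equation}\label{eq:ab}
\E\big[|\C(a)||\C(b)|;\,a\nlr b,\ z\lr b\big]\le\bchi^{\,2}\,T^2(z,b),
\end{equation}
and similarly with $a$ and $b$ exchanged. Here $T^2$ is the matrix square. We combine this with \eqref{eq:tri}.
\begin{itemize}
\item Since $T_0(x,y)\le CG(a,b)$ and $T^2G$ has bounded entries, $\mathcal R_1=O(V^{-4/3}\bchi^{\,2}V)=O(V^{1/3})$.
\item For the terms $z\in B$ of $r_2$, sum first over $a$, which gives a factor $Cn^2$. The sum over $z$ then gives $(T^2T_0)(b,y)\le CR^{6-d}+o(1)$, since $|b-y|=R$. The terms $z\in A$ are symmetric. So $\mathcal R_2\le C\varphi^2n^2V^{1/3}(R^{6-d}+o(1))$.
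\item For every $z$, \eqref{eq:ab} gives
\[\E\big[|\C(a)||\C(b)|\,Tf(z);\,a\nlr b\big]\le\bchi^{\,2}\big(V^{-2/3}\bchi+V^{-1/3}(TJT^2)(z,b)\big)=O(V^{1/3}).\]
The entries of $T_0+T_0^2$ sum to $O(Vn^4)$, so $\mathcal R_3=O(n^4)$.
\end{itemize}
Thus $\mathcal R_1$ and $\mathcal R_3$ are $o(n^2V^{1/3})$. Finally, $V^{4/3}\Phi=\sum_{a,b\in\Lambda}\E[F(\C(a),\C(b));a\nlr b]$, and the pairs $(a,b)\notin\Lambda'\times\Lambda'$ contribute at most $C\xi\varphi^2V^{4/3}$ to this sum. Altogether,
\begin{equation}\label{eq:N1}
\E\mathcal N\ge c_\xi n^{2-d}V^{4/3}\big(\Phi-C\xi\varphi^2\big)-n^2V^{1/3}\big(C\varphi^2R^{6-d}+o(1)\big).
\end{equation}

\emph{Clean pairs create contacts.} Let $(a,b)$ be clean with $F(A,B)>0$. Let $a'$ be the vertex of $S_a\cap A$ closest to $x$, and $b'$ the vertex of $S_b\cap B$ closest to $y$. By (ii), $a'\ne x$ and $b'\ne y$. Open all the edges of $S_a$ between $a'$ and $x$, and all the edges of $S_b$ between $b'+\mathbf e$ and $y$. Call the new configuration $\tilde\omega$.

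Let $D$ be the union of the old clusters of the vertices from $a'+\mathbf e$ to $x$ and from $b'+\mathbf e$ to $y$. By (i), $D$ is disjoint from $U$, and by (ii) it is connected in $\tilde\omega$. So $\tilde A=A\cup D$ and $B$ are distinct clusters of $\tilde\omega$, and the edge $\{b'+\mathbf e,b'\}$ lies between them. By (iii), $|D|<|A|$ and $K_{\tilde AB}\le2\eta m_{\tilde A}m_B$. The edge $\{a',a'+\mathbf e\}$ is a bridge of $\tilde A$ that separates $b'+\mathbf e$ from more than half of $\tilde A$. Its distance from $b'+\mathbf e$ inside the cluster is at most $Ln^2+2R$.

We count the ways to undo this operation, given $\tilde\omega$ and $b'$. Any two bridges that separate $b'+\mathbf e$ from more than half of its cluster separate it from a common vertex. They therefore lie on a common shortest path from $b'+\mathbf e$, at different distances. So there are at most $Ln^2+2R+1$ choices for $a'$. There are then at most $C(R)$ choices for $a$, $b$ and the original set of open edges. The probability of the original set of open edges is at most $C(R)$ times that of $\tilde\omega$. Hence
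\begin{equation}\label{eq:N2}
\E\mathcal N\le C(R,L)\,n^2\,\E\sum_{A\ne B}e(A,B)\,m_Am_B\,\1\{K_{AB}\le2\eta m_Am_B\}\le2\eta\,C(R,L)\,n^2V^{1/3}\varphi^2 .
\end{equation}
Since $n^{2-d}V^{4/3}\asymp n^2V^{1/3}$, the bounds \eqref{eq:N1} and \eqref{eq:N2} imply \eqref{eq:lower}.
\end{proof}

\section{The box and the torus: Proofs of Theorems~\ref{thm:box} and~\ref{thm:torus}}\label{sec:end}

By Lemma~\ref{lem:H12} and Propositions~\ref{pro:H3} and~\ref{pro:H4}, Theorem~\ref{thm:crit} applies to both graphs. Let $(a_n,b_n,\tau_n)$ be the resulting parameters, and put $p_n=1-\exp(-\beta_*-\tau_nV^{-1/3})$. Time $\tau_n+b_n\lambda$ corresponds to
\[p=p_n+(1-p_n)b_n\lambda V^{-1/3}+O(V^{-2/3}),\]
locally uniformly in $\lambda$. Replacing $b_n$ by $(1-p_n)b_n$ gives \eqref{eq:main}. It remains to locate $p_n$.

In the box, $\chi(\beta_c)\asymp n^2=o(V^{1/3})$ by \eqref{eq:HMS} and \eqref{eq:CH}. Since $\chi(\beta_*)\asymp V^{1/3}$, we have $\beta_c<\beta_*$. Proposition~\ref{pro:window} then gives $\beta_*-\beta_c\asymp n^{-2}$, and so $p_n-p_c\asymp n^{-2}$. This proves Theorem~\ref{thm:box}.

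On the torus, $\chi(\beta_c)\asymp V^{1/3}$ \cite{HMS}. By Proposition~\ref{pro:window}, $V^{1/3}(\beta_c-\beta_*)$ is bounded below. It is also bounded above: otherwise \eqref{eq:main} and monotonicity would make $V^{-1/3}\chi(\beta_c)$ unbounded, since $\|\bg(\lambda)\|_2\to\infty$ as $\lambda\to+\infty$. This proves Theorem~\ref{thm:torus}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\tau_n$ is bounded, (a) follows from Proposition~\ref{pro:window}, (H1) and the monotonicity of $\chi$. For (b), the squared norm of the left side of \eqref{eq:main} at a fixed $\lambda$ converges in distribution. It is uniformly integrable by \eqref{eq:mom} and monotonicity in time. Finally, (c) follows from \eqref{eq:main} and the monotonicity of $|\C_1(p)|$, because $\gamma_1(\lambda)$ tends to $0$ as $\lambda\to-\infty$ and to $\infty$ as $\lambda\to+\infty$.
\end{proof}

\end{document}
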